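\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Tb}{\mathbb{T}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}

\title{Mott's formula for the one-dimensional Anderson model -- duality identities and the exact constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

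\begin{document}
\maketitle

\begin{abstract}
We study the low-frequency conductivity of the Anderson model on $\Zb$. We obtain two identities by pairing the transfer matrix process at two energies with its dual. The first expresses the current-current correlation as a weighted negative moment of an exponential functional on a deterministic horizon. The second evaluates the weight in terms of the density of states $D$ and the Lyapunov exponent $\gamma$. From these we deduce Mott's formula
\[
\sigma(\omega)\sim\frac{\pi D(E_F)^2}{2\gamma(E_F)^3}\,\omega^2\log^2\frac1\omega,\qquad\omega\downarrow0.
\]
It holds for every bounded and compactly supported single-site density, at any strength of the disorder, and for all but finitely many Fermi energies $E_F$ in the spectrum. The best earlier rigorous result known to us is an upper bound of order $\omega^2\log^3(1/\omega)$ for a frequency average of $\sigma$.
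\end{abstract}

\section{Introduction, earlier work and motivation}

Let $(V_n)_{n\in\Zb}$ be independent random variables with a common density $\rho$, which is bounded and has compact support. Denote by
\[
(H\psi)_n=\psi_{n+1}+\psi_{n-1}+V_n\psi_n,\qquad\psi\in\ell^2(\Zb),
\]
the associated Anderson operator. Its spectrum is pure point and its eigenfunctions decay exponentially \cite{KS}. The system nevertheless absorbs energy from an electric field of frequency $\omega>0$, at a rate measured by the real part $\sigma(\omega)$ of the ac conductivity. Mott \cite{Mott} argued that in a localized system of dimension $d$ the absorption comes from resonant pairs of states at a distance of order $\log(1/\omega)$. He predicted that, at zero temperature, $\sigma(\omega)$ is of order $\omega^2\log^{d+1}(1/\omega)$.

For $d=1$ and weak disorder, Berezinskii \cite{Ber} obtained this law by a summation of diagrams, see also \cite{GDP,ISOF}. Kirsch, Lenoble and Pastur \cite{KLP} derived it in the regime of strong localization from an expansion in the density of wells. These derivations are not proofs. On the mathematical side, Klein, Lenoble and M\"uller \cite{KLM} constructed the conductivity as a measure $\Sigma$ and proved, in the localized regime, that
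\begin{equation}\label{eq:KLM}
\frac1\omega\Sigma\bigl((0,\omega]\bigr)\leq C\omega^2\log^{d+2}\frac1\omega
\end{equation}
for small $\omega$. This has one logarithm more than predicted. Further properties of $\Sigma$ and of the current-current correlation measure are given in \cite{BH,CGH,KM}. We are not aware of a proof, for this model, of an upper bound with Mott's exponent or of a matching lower bound.

Our first goal is to express the current correlations as negative moments of an exponential functional, a viewpoint suggested by the work of Palmowski, Sariev and Savov \cite{PSS}. The moments of the exponential functional $I(t)=\int_0^te^{-\xi_s}ds$ of a L\'evy process are rarely explicit, see the survey \cite{MS}. It is shown in \cite{PSS} that the unknown factors cancel once $I$ is paired with the functional $\hat I$ of the dual process. If $\xi$ is unkilled and not compound Poisson, then
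\begin{equation}\label{eq:PSS}
\int_0^t\Eb\bigl[I^{-z}(t-s)\bigr]\,\Eb\bigl[\hat I^{z-1}(s)\bigr]ds=\frac{\pi}{\sin\pi z},\qquad0<z<1,
\end{equation}
and for symmetric $\xi$ the self-dual point $z=1/2$ gives a universal moment. In the Anderson model, the Wronskian of two solutions at nearby energies is an exponential functional on a deterministic horizon, and the dual process is the same chain read from right to left. The increments are now dependent, so the Bernstein-gamma functions behind \eqref{eq:PSS} are not available, and we use a different but analogous pairing, of the chain with its dual. In Lemma \ref{lem:pair} it cancels the norms of the eigenfunctions and places the conductivity at the self-dual point. In Lemma \ref{lem:const} it cancels the unknown stationary laws and leaves an explicit constant.

Our second goal is to deduce Mott's formula in dimension one with its exact constant, see Theorem \ref{thm:main} and Corollary \ref{cor:main}. The result concerns the density of $\Sigma$, and not only its averages. It also gives the spatial profile of the current correlations.

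Section \ref{sec:main} sets up the notation, states the results and discusses them. All proofs are in Section \ref{sec:proofs}.

\section{Main results}\label{sec:main}

\subsection{Definitions and notation}

The almost sure spectrum of $H$ is $\supp\rho+[-2,2]$. It differs by finitely many points from the open set $\Omega=\supp\rho+(-2,2)$. We fix $E_F\in\Omega$. Throughout, the energies $E<E'$ lie in a sufficiently small compact interval around $E_F$, and
\[
\omega=E'-E,\qquad\Lambda=\log(1/\omega).
\]
The symbol $o(\cdot)$ refers to the limit $(E,E')\to(E_F,E_F)$. Positive constants $C,c$ may change from line to line and do not depend on $E,E'$. We write $N$ for the integrated density of states.

The current through the bond $(n,n+1)$ is $j_n=i(|\delta_n\rangle\langle\delta_{n+1}|-|\delta_{n+1}\rangle\langle\delta_n|)$, and the velocity is the strongly convergent sum $\dot X=i[H,X]=\sum_nj_n$. The current-current correlation measure $\Mc$ and its spatial components $\Mc_n$ are the finite measures on $\Rb^2$, signed in the second case, given by
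\[
\Mc(B\times B')=\Eb\langle\delta_0,\dot X\one_B(H)\dot X\one_{B'}(H)\delta_0\rangle,\qquad
\Mc_n(B\times B')=\Eb\Tr\bigl[j_0\one_B(H)j_n\one_{B'}(H)\bigr].
\]
On $(0,\infty)$, the conductivity measure of \cite{KLM} is given by the Kubo formula
\begin{equation}\label{eq:Kubo}
\Sigma(B)=\pi\iint_{E\leq E_F<E'}\frac{\one_B(E'-E)}{E'-E}\,\Mc(dE,dE').
\end{equation}

Let $\psi$ and $\varphi$ be nonzero real solutions of the eigenvalue equation at the energies $E$ and $E'$, not necessarily in $\ell^2$. Put $\Psi_n=(\psi_n,\psi_{n+1})$ and $\Phi_n=(\varphi_n,\varphi_{n+1})$. Then $\Psi_n=M_n\Psi_0$, where
\[
M_n=A_n\cdots A_1,\qquad A_n=A(E-V_n),\qquad A(y)=\begin{pmatrix}0&1\\-1&y\end{pmatrix}.
\]
We use the theorems of Furstenberg and Le Page in the following locally uniform form, see \cite{BL} and \cite[Sections 2--3]{Buc}. The Lyapunov exponent $\gamma(E)$ is positive and continuous. For each $\eta>0$ there are $C,c>0$ such that, for all unit vectors $u$ and all $n\geq1$,
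\begin{equation}\label{eq:LD}
\Pb\bigl(\bigl|\log|M_nu|-n\gamma(E)\bigr|>\eta n\bigr)\leq Ce^{-cn}.
\end{equation}
We abbreviate $\gamma=\gamma(E_F)$.

The Wronskian $W_n=\det(\Psi_n,\Phi_n)$ satisfies
\begin{equation}\label{eq:W}
W_n=W_0+\omega I_n,\qquad I_n=\sum_{k=1}^n\psi_k\varphi_k.
\end{equation}
Let $\Tb=\Rb/\pi\Zb$ be the set of directions and $e_\theta=(\cos\theta,\sin\theta)$. Let $\theta_n,\theta_n'\in\Tb$ be the directions of $\Psi_n,\Phi_n$. When $\varphi=\psi$, the sum $I_n=\sum_{k\le n}\cos^2\theta_k\,e^{2\log|\Psi_k|}$ is the exponential functional of the Markov additive process $(\theta_k,\log|\Psi_k|)$ up to time $n$.

The pair $x_n=(\theta_n,\theta_n')$ is a Feller chain on $\Tb^2$. Two orbits at the same energy, started from unit vectors, satisfy $|\sin(\theta_n-\tilde\theta_n)|\leq(|\Psi_n||\tilde\Psi_n|)^{-1}$, so they merge by \eqref{eq:LD}. Hence the chain has a unique stationary law, which attracts every initial law. Under $\Pb_x$ the chain starts from $x$, with $|\Psi_0|=|\Phi_0|=1$. Under $\Pb$ it is stationary and indexed by $\Zb$, and $\Fc_n$ is generated by $(x_k,V_k)_{k\leq n}$. The ratios $W_k/W_n$ do not depend on the normalization of the solutions.

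For $x=(\theta,\theta')$, let $\vt(x)\in[0,\pi)$ be $\theta'-\theta$ modulo $\pi$, and put $\vt_n=\vt(x_n)$. Thus $|W_n|=|\Psi_n||\Phi_n|\sin\vt_n$. A matrix $A\in SL_2(\Rb)$ acts on $\Tb$ with derivative $|Ae_\theta|^{-2}$, and its diagonal action on $\Tb^2$ preserves
\[
\lambda(dx)=\frac{d\theta\,d\theta'}{\sin^2\vt(x)}.
\]
Exchanging the two coordinates of $\Rb^2$ conjugates $A(y)$ into $A(y)^{-1}$. So the \emph{dual chain}, which is driven by the inverse matrices, is the image of $(x_n)$ under
\[
x\mapsto\hat x=(\pi/2-\theta,\ \pi/2-\theta').
\]
Off the diagonal, $\vt(\hat x)=\pi-\vt(x)$.

\subsection{Duality identities}

We begin with the stationary law of the dual chain.

\begin{lemma}\label{lem:bound}
The stationary law of $(x_n)$ has a density $p$ with respect to $d\theta\,d\theta'$, and
\begin{equation}\label{eq:bound}
p(x)\leq\frac{C\omega}{\omega^2+\sin^2\vt(x)}.
\end{equation}
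The function $h(x)=p(\hat x)\sin^2\vt(x)$ satisfies $h\leq C\omega$ and, for $n\geq0$ and almost every $x$,
\begin{equation}\label{eq:harm}
h(x)=\Eb_x\Bigl[\bigl(1+\omega I_n/W_0\bigr)^{-2}h(x_n)\Bigr].
\end{equation}
\end{lemma}

Halving the exponent in \eqref{eq:harm}, and starting the chain from its own stationary law, gives the current correlations.

\begin{lemma}\label{lem:pair}
Near $(E_F,E_F)$ and on $\{E<E'\}$, the measures $\Mc_n$ and $\Mc_{-n}$, $n\geq0$, have the density
\begin{equation}\label{eq:pair}
m_n(E,E')=m_{-n}(E,E')=\Eb\Bigl[\bigl(1+\omega I_n/W_0\bigr)^{-1}h(x_n)\Bigr].
\end{equation}
Moreover, $|m_n|\leq C\omega^{-3/2}e^{-c|n|}$, and $\Mc$ has the density $m=\sum_{n\in\Zb}m_n$ there.
\end{lemma}

\begin{remark}
For $0\le z\le1$, consider the pairing
\[
\Eb\bigl[|W_0/W_n|^{2z}h(x_n)\bigr]=\int h(\hat x)\,\Eb_x\bigl[|W_0/W_n|^{2z}h(x_n)\bigr]\lambda(dx).
\]
The map $x_0\mapsto x_n$ has Jacobian $(W_0/W_n)^2$ with respect to $\lambda$. Passing to the dual chain therefore shows that the pairing is invariant under $z\mapsto1-z$, as in \eqref{eq:PSS}. Formula \eqref{eq:pair} is its signed version at $z=1/2$. Matching left and right solutions at two energies goes back to Halperin \cite{Hal}. Rigorous formulae of this kind at one energy appear in \cite{KS,Duc}.
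\end{remark}

We have no formula for $h$. On the scales that matter, a second pairing with the dual determines it.

\begin{lemma}\label{lem:const}
The function $N$ has a continuous and positive derivative $D$ on $\Omega$. Put
\[
c_*=\frac{D(E_F)}{2\gamma}.
\]
For every $\eps\in(0,1/2)$ we have $h(x)=(c_*+o(1))\,\omega$, uniformly over almost all $x$ such that $\omega^{1-\eps}\leq\pi-\vt(x)\leq\omega^\eps$.
\end{lemma}

\begin{remark}
Equivalently, $p(x)\sim c_*\omega/\vt^2$ for $\omega^{1-\eps}\leq\vt\leq\omega^\eps$. This is a local tail estimate of Kesten type, with exponent one. The identification of $c_*$ is modelled on Goldie's implicit renewal argument \cite{Gol}.
\end{remark}

\subsection{Mott's formula}

The following is our main result.

\begin{theorem}\label{thm:main}
Let $\rho$ be bounded with compact support, and let $E_F\in\Omega$. As $(E,E')\to(E_F,E_F)$ with $E<E'$,
\begin{equation}\label{eq:profile}
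\sup_{n\in\Zb}\left|\frac{m_n(E,E')}{\omega^2\Lambda}-\frac{D(E_F)^2}{2\gamma^2}\Bigl(1-\frac{\gamma|n|}{\Lambda}\Bigr)^+\right|\longrightarrow0,
\end{equation}
and
\begin{equation}\label{eq:m}
m(E,E')\sim\frac{D(E_F)^2}{2\gamma^3}\,\omega^2\Lambda^2.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:main}
Under the same assumptions, $\Sigma$ has a density $\sigma$ on some interval $(0,\omega_0)$ and, as $\omega\downarrow0$,
\[
\sigma(\omega)\sim\frac{\pi D(E_F)^2}{2\gamma^3}\,\omega^2\log^2\frac1\omega,\qquad
\frac1\omega\Sigma\bigl((0,\omega]\bigr)\sim\frac{\pi D(E_F)^2}{6\gamma^3}\,\omega^2\log^2\frac1\omega.
\]
\end{corollary}

\begin{remark}
The proof of \eqref{eq:KLM} counts, by Minami's estimate, all pairs of eigenvalues near $E_F$ in a box of side $C\Lambda$. In Mott's picture only a fraction of order $1/\Lambda$ of these pairs is resonant, which accounts for the additional logarithm. Formula \eqref{eq:pair} gives each pair its exact weight.
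\end{remark}

\subsection{An example and discussion}

Let $V_0$ be uniform on $[-w,w]$, as in Anderson's original model. Then $\Omega=(-2-w,2+w)$, so Corollary \ref{cor:main} applies for every $w>0$ and every Fermi energy in the interior of the spectrum.

The constant agrees with the following form of Mott's heuristic argument, which is not used in the proofs. Two states at distance $r$, with detuning $\delta$ and tunnelling amplitude $\mathsf t=e^{-\gamma r}$, hybridize into levels with gap $\omega=(\delta^2+4\mathsf t^2)^{1/2}$ and velocity matrix element $r\mathsf t$. Give such pairs the intensity $D^2\,dr\,d\delta$ and substitute $2\mathsf t=\omega\sin\phi$. This leads to
\[
m\approx D^2\int_{2\mathsf t<\omega}\frac{2\omega\,r^2\mathsf t^2}{\sqrt{\omega^2-4\mathsf t^2}}\,dr\approx\frac{D^2\omega^2\Lambda^2}{2\gamma^3}\int_0^{\pi/2}\sin\phi\,d\phi,
\]
which is \eqref{eq:m}. The current of such a pair is constant between its two centres. The triangle in \eqref{eq:profile} is the overlap of an interval of length $\Lambda/\gamma$ with its translate by $n$, so the theorem identifies the Mott length as $\Lambda/\gamma$.

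Our method relies on transfer matrices and on the density $\rho$. It does not cover $d\geq2$, or singular laws such as Bernoulli potentials.

\section{Proofs}\label{sec:proofs}

We first prove the two lemmas which lead to \eqref{eq:pair}.

\begin{proof}[Proof of Lemma \ref{lem:bound}]
Let $(a,b)$ be uniform on $[1,2]^2$, and let $p_0$ be the density of the pair given by $\tan\theta=a+bE$ and $\tan\theta'=a+bE'$. Let $p_k$ be the density after $k$ steps, and put $\hat p_k(x)=p_k(\hat x)$. A change of variables and the reflection give
\begin{equation}\label{eq:rec}
\hat p_{k+n}(x)=\Eb_x\bigl[|\Psi_n|^{-2}|\Phi_n|^{-2}\hat p_k(x_n)\bigr].
\end{equation}
By \eqref{eq:LD} we can fix $n\geq4$ such that $\Eb\log|M_nu|\geq1$ for all unit vectors $u$ and all energies under consideration. Choose $C_1\geq1$ such that, under every $\Pb_x$,
\[
|W_n-W_0|\leq C_1\omega,\qquad C_1^{-1}\leq|\Psi_n||\Phi_n|\leq C_1.
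\]
Put $K=12C_1$, $s=\sin\vt(x)$ and $s_n=\sin\vt_n$. Define
\[
w(x)=s^{-2}(2-K\omega/s)\ \text{ if }s\geq K\omega,\qquad w(x)=(K\omega)^{-2}\ \text{ if }s\leq K\omega.
\]
Then $w$ is comparable to $(\omega^2+s^2)^{-1}$. We claim that $\hat p_k\leq B\omega w$ for all $k$, where $B$ is a large constant. For $k<n$ this holds because $\hat p_k\leq C/\omega$ and $\hat p_k$ vanishes for $s>C\omega$. We assume the claim for $k$ and prove it for $k+n$.

Suppose first that $s\geq2C_1K\omega$, and put $\eta=C_1\omega/s\leq1/2$. Then $|W_n/W_0-1|\leq\eta$ and $s_n\geq K\omega$. Jensen's inequality gives
\[
\Eb_x[1/s_n]\geq\frac{\Eb_x\bigl[|\Psi_n||\Phi_n|\bigr]}{(1+\eta)s}\geq\frac2s.
\]
Since $(1-\eta)^{-2}\leq1+6\eta$, we obtain from \eqref{eq:rec}
\[
\frac{s^2\hat p_{k+n}(x)}{B\omega}\leq\Eb_x\Bigl[\frac{W_0^2}{W_n^2}\Bigl(2-\frac{K\omega}{s_n}\Bigr)\Bigr]\leq(1+6\eta)\Bigl(2-\frac{2K\omega}{s}\Bigr)\leq2-\frac{K\omega}s.
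\]

Suppose next that $s<2C_1K\omega$. We show that, for every $\eps>0$, the law of $x_n$ under $\Pb_x$ is the sum of a measure of mass at most $\eps$ and a measure with density at most $C_\eps/\omega$, provided $\omega$ is small. We have $\partial\theta_n/\partial V_i=-\psi_i^2/|\Psi_n|^2$, and likewise for $\theta_n'$. Hence the Jacobian of $(V_3,V_4)\mapsto x_n$ is
\begin{equation}\label{eq:Jac}
\frac{W_3\,(\psi_3\varphi_4+\psi_4\varphi_3)}{|\Psi_n|^2|\Phi_n|^2}.
\end{equation}
Choose the signs so that $\Phi_0=\Psi_0+O(\omega)$, and write $W_0=\omega t$ with $|t|\leq2C_1K$. The numerator in \eqref{eq:Jac} equals $\omega(P+O(\omega))$, where
\[
P=2\psi_3\psi_4\,(t+\psi_1^2+\psi_2^2+\psi_3^2).
\]
This is a nonzero polynomial in $V_1,V_2,V_3$. Indeed, $\psi_2$ is not identically zero, so $\psi_3$ has degree one in $V_2$ and $\psi_4$ has degree one in $V_3$. The parameters $(E,\Psi_0,t)$ range over a compact set, so there is $\delta>0$ with $\Pb(|P|\leq\delta)\leq\eps$ for all of them. On $\{|P|>\delta\}$ the Jacobian has modulus at least $c\delta\omega$. Given the other potentials, prescribing $x_n$ imposes two equations of degree at most two on $(V_3,V_4)$, which have at most four nondegenerate solutions. The area formula now yields the decomposition.

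As $\hat p_k$ has integral one, \eqref{eq:rec} gives in this second case
\[
\hat p_{k+n}(x)\leq C_1^2\bigl(\eps\sup\hat p_k+C_\eps/\omega\bigr)\leq C(\eps B+C_\eps)\,\omega w(x),
\]
with $C$ independent of $\eps$ and $B$. Taking $\eps=1/(2C)$ and then $B\geq2CC_\eps$ proves the claim.

The laws $p_k(x)dx$ converge weakly to the stationary law. By the claim, the limit has a density satisfying \eqref{eq:bound}, and $p_k\to p$ weakly-$*$ in $L^\infty$. As in \eqref{eq:Jac}, the Jacobian of $(V_1,V_2)\mapsto x_2$ has numerator $W_1(\psi_1\varphi_2+\psi_2\varphi_1)$. For almost every $x$ this is a nonzero polynomial in $V_1$, so $x_2$ has a density under $\Pb_x$. Then \eqref{eq:rec} with two steps shows that
\begin{equation}\label{eq:ae}
p_k\to p\quad\text{almost everywhere.}
\end{equation}
Letting $k\to\infty$ in \eqref{eq:rec} and multiplying by $\sin^2\vt(x)=W_0^2$, we get \eqref{eq:harm}.
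\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:pair}]
Let $L>n$, and let $(a,b)$ and $(a^*,b^*)$ be uniform on $[1,2]^2$, independent of each other and of the potential. Impose the eigenvalue equation at the sites $-L<k\leq L$, together with
\[
\psi_{-L+1}=(a+bE)\psi_{-L},\qquad\psi_L=(a^*+b^*E)\psi_{L+1}.
\]
After multiplying $\psi_{-L}$ by $\sqrt b$ and $\psi_{L+1}$ by $\sqrt{b^*}$, this is the eigenvalue problem of a Jacobi matrix $H_L$ which agrees with $H$ away from the ends. Its eigenvalues are simple, and the normalization reads
\[
b\psi_{-L}^2+\sum_{-L<k\leq L}\psi_k^2+b^*\psi_{L+1}^2=1.
\]
Define $\Mc^L_n$ like $\Mc_n$, with $H_L$ in place of $H$. Since $\langle\psi,j_k\varphi\rangle=iW_k$, it is the expectation of the measure which gives each pair of eigenvalues the mass $W_0W_n$, computed from the normalized eigenfunctions. The measures $\Mc_n^L$ have uniformly bounded supports and total variation at most $2$. Each of their moments equals that of $\Mc_n$ for large $L$. Hence $\Mc_n^L\to\Mc_n$ weakly. The symmetry of $W_0W_n$ and translation invariance also give $\Mc_{-n}=\Mc_n$.

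Fix everything except $(a^*,b^*)$. Let $\psi,\varphi$ satisfy the left boundary condition at $E,E'$, and put $y(E)=\psi_L/\psi_{L+1}$. Both energies are eigenvalues exactly when
\[
a^*+b^*E=y(E),\qquad a^*+b^*E'=y(E').
\]
These equations determine $(a^*,b^*)$ as a function of $(E,E')$. Letting $E'\to E$ in \eqref{eq:W} shows that $b^*-\frac{dy}{dE}=\psi_{L+1}^{-2}$ for a normalized eigenfunction. Therefore
\[
da^*db^*=\frac{dE\,dE'}{\omega\,\psi_{L+1}^2\varphi_{L+1}^2}.
\]
By the definition of $p_0$, we also have
\[
\frac{\one\{(a^*,b^*)\in[1,2]^2\}}{\omega\,\psi_{L+1}^2\varphi_{L+1}^2}=\frac{\hat p_0(x_L)}{|\Psi_L|^2|\Phi_L|^2}.
\]
The area formula shows that $\Mc_n^L$ has the density
\[
\Eb\Bigl[\frac{W_0W_n}{|\Psi_L|^2|\Phi_L|^2}\,\hat p_0(x_L)\Bigr]
=\int p_L(x)\,\Eb_x\Bigl[\frac{W_0W_n}{|\Psi_n|^2|\Phi_n|^2}\,\hat p_{L-n}(x_n)\Bigr]dx.
\]
On the left, the integrand is homogeneous of degree zero in $\psi$ and in $\varphi$, so the normalizations have cancelled. The equality is then the Markov property together with \eqref{eq:rec}. By \eqref{eq:ae} and $p_k\leq C/\omega$, we may let $L\to\infty$ under the integral sign. This gives \eqref{eq:pair}.

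Take unit initial vectors and put $Y=|\Psi_n||\Phi_n|$. Since $|W_0W_n|\leq Y$, we have $|m_n|\leq C\omega^{-1}\Eb[Y^{-1}]$. As $\int_\Tb|Ae_\theta|^{-2}d\theta=\pi$ for $A\in SL_2(\Rb)$, we also have $\Eb[Y^{-2}]\leq\pi^2\sup p\leq C/\omega$. By \eqref{eq:LD} and the Cauchy--Schwarz inequality,
\[
\Eb[Y^{-1}]\leq e^{-\gamma n}+\Eb[Y^{-2}]^{1/2}\,\Pb(Y<e^{\gamma n})^{1/2}\leq C\omega^{-1/2}e^{-cn}.
\]
Finally, translation invariance gives $\Mc(B\times B')=\Eb\Tr[j_0\one_B(H)\dot X\one_{B'}(H)]$. The partial sums of $\sum_nj_n$ are bounded and converge strongly, and $j_0$ has finite rank. So $\Mc(B\times B')=\sum_n\Mc_n(B\times B')$, and the last assertion follows.
\end{proof}

The proof of Lemma \ref{lem:const} needs three auxiliary results. We first observe that
\begin{equation}\label{eq:semi}
\text{the closed semigroup generated by }\{A(E-v):v\in\supp\rho\}\text{ is }SL_2(\Rb)
\end{equation}
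whenever $E\in\Omega$. Indeed, $|E-v|<2$ for uncountably many $v\in\supp\rho$. The corresponding matrices are elliptic, so their inverses are limits of their powers. The products $A(y)A(y')^{-1}$ and $A(y')^{-1}A(y)$ are the lower and upper unipotent matrices with parameters $\pm(y-y')$. These parameters generate a dense subgroup of $\Rb$, and \eqref{eq:semi} follows.

\begin{lemma}\label{lem:one}
The stationary law of $(\theta_n)$ has a density $f_E(\theta)$ which is continuous and positive on $\Omega\times\Tb$. The dual density $\hat f_E(\theta)=f_E(\pi/2-\theta)$ satisfies
\begin{equation}\label{eq:one}
\hat f_E(\theta)=\Eb\bigl[|A_1e_\theta|^{-2}\hat f_E(A_1\theta)\bigr],\qquad\int_\Tb\hat f_E(\theta)\,\Eb\log|A_1^{-1}e_\theta|\,d\theta=\gamma(E).
\end{equation}
\end{lemma}

\begin{proof}
The variable $r_n=\tan\theta_n$ obeys $r_n=E-V_n-1/r_{n-1}$. Its stationary law has no atom at $0$, and hence none at $\infty$. So it has a density $k\leq\sup\rho$, and
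\[
k(r)=\int\rho(v)\,k^*(E-v-r)\,dv,\qquad k^*(y)=y^{-2}k(1/y).
\]
Since $\rho$ has compact support, $k(r)\leq Cr^{-2}$, and so $k^*$ is bounded. The continuity of translations of $\rho$ in $L^1$ makes $k$ equicontinuous, locally uniformly in $E$. The same formula then gives $r^2k(r)\to k(0)$ uniformly as $|r|\to\infty$. Thus the functions $f_E=(1+r^2)k$ are equicontinuous on $\Tb$, and the uniqueness of the stationary law gives continuity in $E$.

The identities \eqref{eq:one} are stationarity and Furstenberg's formula for the dual chain. By the first of them, the zero set of $\hat f_E$ is invariant under the semigroup in \eqref{eq:semi}. It is therefore empty.
\end{proof}

We now measure the angle between the two solutions with the dual law. One step of the chain consists of two moves. First $A_n$ acts on both directions, which gives $\tilde x_n=A_nx_{n-1}$. Then $\tan\theta'$ is increased by $\omega$, which advances $\theta'$ by $\omega\cos^2\theta_n'+O(\omega^2)\in[0,\omega]$. Lift the angles to $\Rb$, starting from $\theta_0'-\theta_0=\vt_0$ and using the same lift of $A_n$ for both. Put
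\[
\xi_n=\int_{\theta_n}^{\theta_n'}\hat f_E(\theta)\,d\theta.
\]
The fractional part of $\xi_n$ is $\xi(x_n)$, where $\xi(x)=\int_\theta^{\theta+\vt(x)}\hat f_E$. By \eqref{eq:one}, the first move is a martingale step for $(\xi_n)$, and it does not change the integer part. The second move adds an amount $\Delta_n\in[0,C\omega]$.

\begin{lemma}\label{lem:slip}
The function $N$ is differentiable on $\Omega$, with derivative $D(E)=\int_\Tb f_E\hat f_E\cos^2\theta\,d\theta$. Moreover,
\begin{equation}\label{eq:slip}
\Eb[\Delta_1]=(D(E_F)+o(1))\,\omega,\qquad\Pb(\vt_0>\pi/2)\leq(c_*+o(1))\,\omega\Lambda.
\end{equation}
\end{lemma}

\begin{proof}
Define $D$ by the displayed integral. We have $\Delta_1=\omega\hat f_E(\theta_1')\cos^2\theta_1'+o(\omega)$, and $\theta_1'$ has density $f_{E'}$. This gives the first relation in \eqref{eq:slip}. By Sturm's oscillation theorem, $(\theta_n'-\theta_n)/\pi$ differs by a bounded amount from the number of Dirichlet eigenvalues of the box $[1,n]$ in $(E,E']$. The same is true of $\xi_n$, so $\Eb[\Delta_1]=N(E')-N(E)$. As $E_F\in\Omega$ is arbitrary, $N'=D$. This formula for $N'$ is classical, compare \cite{ST}.

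Fix a small $\delta>0$ and an even integer $k\sim(1+\delta)\Lambda/(2\gamma)$. Let $T=\inf\{n:\xi_n\geq1\}$, and start the chain from $x$ with $\vt(x)>\pi-\delta$. The process $(1-\xi_n)^+$ is a supermartingale which starts below $C\delta$. Since $\hat f_E$ is bounded below, with probability at least $1-C\delta$ we have $\vt_n>2\pi/3$ for all $n<T$.

On this event, choose the sign of $\varphi$ so that the angle from $\Psi_n$ to $\Phi_n$ is $\vt_n-\pi\in(-\pi/3,0)$ for $n<T$. Then $W_n<0$ and $\langle\Psi_n,\Phi_n\rangle\geq\frac12|\Psi_n||\Phi_n|$. If $T>k$, grouping the terms of \eqref{eq:W} in pairs gives
\[
0>W_k=W_0+\omega\sum_{\substack{1\le n<k\\ n\text{ odd}}}\langle\Psi_n,\Phi_n\rangle\geq-1+\frac\omega2|\Psi_{k-1}||\Phi_{k-1}|.
\]
By \eqref{eq:LD} this has probability $o(1)$. So $\Pb_x(T\leq k)\geq1-C\delta-o(1)$, uniformly in such $x$.

For the stationary chain, $\Pb(T\leq k)\leq\Eb\lfloor\xi_k\rfloor=\Eb[\xi_k-\xi_0]=k\,\Eb[\Delta_1]$. Hence
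\[
\Pb(\vt_0>\pi-\delta)\leq(1+C\delta+o(1))\,c_*\omega\Lambda.
\]
By \eqref{eq:bound}, $\Pb(\pi/2<\vt_0\leq\pi-\delta)\leq C\omega/\delta$. Since $\delta$ is arbitrary, the proof is complete.
\end{proof}

We shall use a standard fact about image measures, see \cite{ABP}.

\begin{quote}
(TV) Let $\mu$ be an absolutely continuous law on $\Rb^3$ with compact support. Let $F_k\to F$ in $C^1$ near that support, where the maps take values in $\Rb^2$ and $dF$ has rank two $\mu$-almost everywhere. Then $\mu\circ F^{-1}$ is absolutely continuous, and $\mu\circ F_k^{-1}\to\mu\circ F^{-1}$ in total variation.
\end{quote}

It applies to $F:(V_1,V_2,V_3)\mapsto M_3u$ for every $u\neq0$, because the Jacobian in $(V_2,V_3)$ is the nonzero polynomial $\psi_2\psi_3$. The next proof is the usual Choquet--Deny argument.

\begin{lemma}\label{lem:Liou}
Let $E\in\Omega$. A bounded continuous function $g$ on $\Rb^2\setminus\{0\}$ which satisfies $g(u)=\Eb[g(A_1u)]$ is constant.
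\end{lemma}

\begin{proof}
By \eqref{eq:semi}, a continuous solution which attains its supremum is constant. By (TV) and $g(u)=\Eb[g(M_3u)]$, the dilates $g(t\,\cdot)$, $t>0$, are locally equicontinuous. Fix $\mu>0$ and put $d(u)=g(\mu u)-g(u)$. Suitable dilates of $d$ converge locally uniformly to a solution $d^*$ which attains the value $\sup d$ on the unit circle. Hence $d^*\equiv\sup d$. The sums $\sum_{i<k}d(\mu^iu)$ telescope, so $k\sup d\leq2\sup|g|$ for every $k$. Thus $d\leq0$. As $\mu$ is arbitrary, $g$ is invariant under dilations. It therefore attains its supremum, and is constant.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:const}]
The statement about $N$ follows from Lemmas \ref{lem:one} and \ref{lem:slip}. Take any sequence of triples $(E,E',s)$ such that $(E,E')\to(E_F,E_F)$, $s\to0$ and $s/\omega\to\infty$. For $u=t^{-1/2}e_\theta$, put
\[
y_s(u)=(\theta,\theta-st),\qquad g_s(u)=h(y_s(u))/\omega.
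\]
It is enough to show that, along a subsequence, $g_s\to c_*$ in $L^\infty_{\rm loc}(\Rb^2\setminus\{0\})$.

We first show that a constant limit exists. By Lemma \ref{lem:bound}, we may assume that $g_s$ converges weakly-$*$ to a bounded function $g$. One step of the chain sends $t$ to $t|A_1e_\theta|^{-2}+O(s+\omega/s)$. So it sends $y_s(u)$ to $y_s(\tilde u)$, where $\tilde u\to A(E_F-V_1)u$ in $C^1$, locally in $(u,V_1)$. Also $W_1/W_0=1+O(\omega/s)$. Let $u_s\to u$, with $y_s(u_s)$ outside the exceptional set of \eqref{eq:harm}. Then \eqref{eq:harm} with $n=3$ and (TV) give
\[
g_s(u_s)\to\Eb[g(M_3u)],
\]
where $M_3$ is taken at the energy $E_F$. The right-hand side is continuous in $u$ by (TV). Hence $g$ has a continuous version, and $g_s\to g$ in $L^\infty_{\rm loc}$. Passing to the limit in \eqref{eq:harm} with $n=1$ and using Lemma \ref{lem:Liou}, we find that $g$ is a constant $\bar c$. By reflection, for any fixed $C$,
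\begin{equation}\label{eq:flat}
p(x)\,dx=(\bar c+o(1))\,\omega\,\lambda(dx)\qquad\text{on }\{s/C\leq\vt\leq Cs\}.
\end{equation}

To find $\bar c$, we test stationarity against $\chi(x)=\min\{\xi(x),2s-\xi(x)\}^+$. This gives
\begin{equation}\label{eq:flux}
\Eb[\chi(x_1)-\chi(\tilde x_1)]=\Eb[\chi(x_0)-\chi(\tilde x_1)].
\end{equation}
The variable on the left is bounded in modulus by $\Delta_1\leq C\omega$, and it equals $\Delta_1$ when $\vt_0\leq cs$. By \eqref{eq:bound} and \eqref{eq:slip}, $\Pb(\vt_0>cs)\leq C\omega/s+C\omega\Lambda\to0$. So the left-hand side of \eqref{eq:flux} is $(D(E_F)+o(1))\,\omega$.

The right-hand side is $\int Rp\,dx$, where $R(x)=\chi(x)-\Eb[\chi(A_1x)]$. For $\vt\leq s/C$ we have $R=0$, by the martingale property of $\xi$. For $\vt\geq Cs$ both terms of $R$ vanish. The remaining region has $\lambda$-measure $O(1/s)$, and $|R|\leq s$ on it. By \eqref{eq:flat}, the right-hand side of \eqref{eq:flux} is therefore $\bar c\,\omega\int R\,d\lambda+o(\omega)$. The invariance of $\lambda$ gives
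\[
\int R\,d\lambda=\lim_{\eta\downarrow0}\Eb\int\chi(x)\Bigl(\one\{\vt(x)>\eta\}-\one\{\vt(A_1^{-1}x)>\eta\}\Bigr)\lambda(dx).
\]
As $\vt\downarrow0$, we have $\chi(x)\sim\hat f_E(\theta)\vt$ and $\vt(A_1^{-1}x)\sim\vt\,|A_1^{-1}e_\theta|^{-2}$, uniformly in $\theta$ and $V_1$. Integrating in $\vt$ and using \eqref{eq:one}, we get
\[
\int R\,d\lambda=\int_\Tb\hat f_E(\theta)\,\Eb\log|A_1^{-1}e_\theta|^2\,d\theta=2\gamma(E).
\]
Thus \eqref{eq:flux} yields $D(E_F)=2\gamma\bar c$, that is, $\bar c=c_*$.
\end{proof}

One more lemma is needed for Theorem \ref{thm:main}. It describes the trajectories along which the angle crosses from $0$ to $\pi$. Introduce the clock
\[
\tau_k=\Lambda^{-1}\log\tan(\vt_k/2),\qquad\text{so that}\quad\sin\vt_k=1/\cosh(\Lambda\tau_k).
\]
We write $a\doteq b$ if $\log(a/b)=o(\Lambda)$, uniformly in the indices involved. By \eqref{eq:LD}, a union bound over $k\ge\sqrt\Lambda$, and the boundedness of the matrices for smaller $k$, we have for any fixed $C$
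\begin{equation}\label{eq:LLN}
|M_ku|\doteq\|M_k\|\doteq e^{\gamma k}\qquad\text{for all }0\le k\leq C\Lambda,
\end{equation}
with probability $1-o(1)$. This holds at both energies, uniformly in the unit vector $u$.

Fix an integer $J\geq4$ and put
\[
\eps=1/J,\qquad B_i=\bigl(-1+i\eps,\,-1+(i+1)\eps\bigr),\qquad l=\Bigl\lfloor\frac{\eps\Lambda}{2\gamma}\Bigr\rfloor,\qquad k_*=(2J-3)l.
\]

\begin{lemma}\label{lem:cross}
Let $G$ be the event that $\tau_{(i-1)l}\in B_i$ for $1\leq i\leq2J-2$, and that $|W_k/W_0-1|\leq\omega^{\eps/2}$ for $0\leq k\leq k_*$. Then $\Pb(G)\geq(c_*\eps-o(1))\,\omega\Lambda$.
\end{lemma}

\begin{proof}
Take a pair of directions with density $p(\hat x)$, independent of everything else. Let $S_k,S_k'$ be solution vectors at $E,E'$ which have these directions at time $k_*$, with $|S_0|=|S_0'|=1$. The direction of $S_k$ is independent of $V_1,\dots,V_k$, so \eqref{eq:LD} applies to $|S_0|/|S_k|$. The pair of directions $(\theta^+,\theta^{+\prime})$ at time $0$ again has density $p(\hat x)$. By \eqref{eq:LLN} and \eqref{eq:bound}, with probability $1-o(1)$ the following hold for $k\leq k_*$:
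\begin{itemize}
\item $|S_k|\doteq|S_k'|\doteq e^{-\gamma k}$, and $\|M_k\|\doteq e^{\gamma k}$ at both energies;
\item for a suitable choice of signs, the angle between $S_0$ and $S_0'$ is at most $\omega\Lambda$.
\end{itemize}
This event is independent of $x_0$, and we work on it. Let $U_k,U_k'$ be the solution vectors started from the rotations of $S_0,S_0'$ by $\pi/2$. Since $\det(S_k,U_k)=\det(S'_k,U'_k)=1$, we have $|U_k|\doteq|U_k'|\doteq e^{\gamma k}$.

Fix a small $\delta>0$. Consider the starting points $x_0=(\theta^+-\alpha,\ \theta^{+\prime}+\beta)$ with
\[
\alpha+\beta=e^{t\Lambda},\qquad-1+\eps+\delta\leq t\leq-1+2\eps-\delta,\qquad\delta\leq\frac{\alpha}{\alpha+\beta}\leq1-\delta.
\]
For these points $\vt_0\sim\alpha+\beta$. By Lemma \ref{lem:const}, their conditional probability is
\begin{equation}\label{eq:mass}
(c_*+o(1))\,\omega\iint\frac{d\alpha\,d\beta}{(\alpha+\beta)^2}=(c_*+o(1))(\eps-2\delta)(1-2\delta)\,\omega\Lambda.
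\end{equation}
We show that all of them lead to $G$ when $\omega$ is small. We have
\[
\Psi_k=S_k\cos\alpha-U_k\sin\alpha,\qquad\Phi_k=S_k'\cos\beta+U_k'\sin\beta.
\]
Taking determinants with $U_k$ and $S_k$ gives $|\Psi_k|\geq\max\{\cos\alpha/|U_k|,\ \sin\alpha/|S_k|\}$. With the triangle inequality, and the same argument for $\Phi_k$, we get
\[
|\Psi_k|\doteq|\Phi_k|\doteq\max\{e^{-\gamma k},e^{t\Lambda+\gamma k}\}.
\]
Put $t_k=t+2\gamma k/\Lambda$, so that $|t_k|\leq1-\eps$ for $0\leq k\leq k_*$. The last display means that
\[
|\Psi_k||\Phi_k|\doteq W_0\,e^{|t_k|\Lambda}.
\]
By \eqref{eq:W}, $|W_k/W_0-1|\leq\omega^{\eps-o(1)}$. In particular $W_k>0$, so $\vt_k$ is the angle between the vectors $\Psi_k$ and $\Phi_k$. Also $\sin\vt_k\doteq e^{-|t_k|\Lambda}$, that is, $|\tau_k|=|t_k|+o(1)$.

It remains to find the sign of $\tau_k$. As long as $t_k\leq-\delta/2$, we have $\sin\vt_k=o(1)$. A single step cannot take an angle $o(1)$ beyond $\pi/2$, so by induction $\vt_k=o(1)$ and $\tau_k<0$. When $t_k\geq\delta/2$, the vectors $\Psi_k$ and $\Phi_k$ make angles $o(1)$ with $-U_k$ and $U_k'$, respectively. By \eqref{eq:W}, $|\det(U_k,U_k')|\leq\omega^{1-o(1)}|U_k||U_k'|$ for all $k\leq k_*$. The same induction shows that the angle between $U_k$ and $U_k'$ is $o(1)$. Hence $\vt_k=\pi-o(1)$ and $\tau_k>0$.

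Thus $\tau_k=t_k+o(1)$ whenever $|t_k|\geq\delta/2$. The number $t_{(i-1)l}$ lies in $B_i$, at distance at least $\delta-o(1)$ from its ends, and $0\notin B_i$. So $G$ occurs. Letting $\delta\downarrow0$ in \eqref{eq:mass} finishes the proof.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $Z=c_*^2\omega^2\Lambda$. For $k\leq n$ and $F\in\Fc_n$, define
\[
\Qb_k(F)=Z^{-1}\,\Eb\bigl[(W_k/W_n)^2h(x_n);F\bigr].
\]
By \eqref{eq:harm}, the value does not depend on the choice of $n$. All events below belong to one $\Fc_n$ with $n$ large, and on it the $\Qb_k$ are measures of total mass $m_0/Z$. Formula \eqref{eq:pair} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:CS}
\frac{m_n}Z=\int\frac{W_n}{W_0}\,d\Qb_0,\qquad\int_F\Bigl|\frac{W_n}{W_0}\Bigr|\,d\Qb_0\leq\Qb_0(F)^{1/2}\,\Qb_n(F)^{1/2}.
\end{equation}
In the rest of the proof, constants do not depend on $\eps$, and $o(1)$ is taken with $\eps$ fixed.

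We first bound the total mass. We have $m_0=\int h(x)h(\hat x)\,\lambda(dx)$, so reflection gives $m_0=2\,\Eb[h(x_0);\tau_0>0]$. By Lemma \ref{lem:cross} and stationarity,
\[
\Pb(\eps<\tau_0<1-\eps)\geq(1-2\eps-o(1))\,c_*\omega\Lambda.
\]
By \eqref{eq:slip}, $\Pb(\tau_0>0)\leq(1+o(1))\,c_*\omega\Lambda$. We use Lemma \ref{lem:const} on $\{\eps<\tau_0<1-\eps\}$, and $h\leq C\omega$ on the rest of $\{\tau_0>0\}$. This gives $m_0/Z\leq2+C\eps+o(1)$. As $\eps$ is arbitrary,
\begin{equation}\label{eq:total}
m_0/Z\leq2+o(1).
\end{equation}

Next we show that crossings carry almost all of this mass. For $1\leq i\leq2J-2$, let $G_i$ be the event $G$ translated so that it starts at time $-(i-1)l$. It ends at time $k_i=(2J-2-i)l$. On $G_i$ we have $\tau_0\in B_i$, so these events are disjoint. On $G_i$ we also have $\tau_{k_i}\in(1-2\eps,1-\eps)$ and $W_0/W_{k_i}=1+o(1)$. Lemmas \ref{lem:const} and \ref{lem:cross} yield $\Qb_0(G_i)\geq\eps-o(1)$. Together with \eqref{eq:total}, this has three consequences:
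\begin{enumerate}
\item[(a)] the complement of $\bigcup_iG_i$ has $\Qb_0$-measure at most $2\eps+o(1)$;
\item[(b)] a union of $q$ of the events $G_i$ has $\Qb_0$-measure $q\eps+O(\eps)+o(1)$;
\item[(c)] $\Qb_n(|\tau_n|>1-3\eps)=\Qb_0(|\tau_0|>1-3\eps)\leq6\eps+o(1)$.
\end{enumerate}

By the exponential bound in Lemma \ref{lem:pair}, we can fix $C_0>1/\gamma$ such that $\sum_{|n|>C_0\Lambda}|m_n|=O(\omega^3)$. Let $0\leq n\leq C_0\Lambda$. We split the first integral in \eqref{eq:CS} into three parts.

The complement of $\bigcup_iG_i$ contributes $O(\sqrt\eps)+o(1)$, by (a), \eqref{eq:CS} and \eqref{eq:total}.

On the events $G_i$ with $k_i\geq n$ we have $W_n/W_0=1+o(1)$. There are $2\eps^{-1}(1-\gamma n/\Lambda)^++O(1)$ such indices. By (b), these events contribute
\[
2\Bigl(1-\frac{\gamma n}\Lambda\Bigr)^++O(\eps)+o(1).
\]

Finally, let $k_i<n$. Suppose that the chain starts from a point with $\tau_0>1-2\eps$, so that $|W_0|\leq2\omega^{1-2\eps}$. By \eqref{eq:W} and \eqref{eq:LLN}, with probability $1-o(1)$ we have, for all $k\leq C_0\Lambda$,
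\[
\sin\vt_k\leq\frac{|W_0|+\omega\sum_{r=1}^k|\Psi_r||\Phi_r|}{|\Psi_k||\Phi_k|}\leq\omega^{1-2\eps-o(1)},
\]
and hence $|\tau_k|>1-3\eps$. The Markov property at time $k_i$, the bound $h\leq C\omega$ and \eqref{eq:slip} now give
\[
\Qb_n\bigl(G_i,\ |\tau_n|\leq1-3\eps\bigr)\leq\frac{C\omega}Z\,\Pb(\tau_0>0)\cdot o(1)=o(1).
\]
By (c), the union of these $G_i$ has $\Qb_n$-measure at most $6\eps+o(1)$. By \eqref{eq:CS}, it contributes $O(\sqrt\eps)+o(1)$.

All the estimates are uniform in $n\leq C_0\Lambda$. Letting $J\to\infty$, we obtain
\[
m_n=2c_*^2\,\omega^2\Lambda\Bigl[\Bigl(1-\frac{\gamma|n|}\Lambda\Bigr)^++o(1)\Bigr]
\]
uniformly in $|n|\leq C_0\Lambda$. With the choice of $C_0$, this proves \eqref{eq:profile}. Summing over $n$ gives $m\sim2c_*^2\omega^2\Lambda^2/\gamma$, which is \eqref{eq:m}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By \eqref{eq:Kubo} and Lemma \ref{lem:pair}, for small $\omega>0$ the measure $\Sigma$ has the density
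\[
\sigma(\omega)=\frac\pi\omega\int_{E_F-\omega}^{E_F}m(E,E+\omega)\,dE.
\]
The first relation follows from \eqref{eq:m}, and the second follows by integration.
\end{proof}

\end{document}
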